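\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\td}{\operatorname{td}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Imm}{\operatorname{Im}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
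\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\olo}{\mathcal{O}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{exm}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\title[Special Lagrangian cycles and stability conditions]{Special Lagrangian cycles and stability conditions on toric manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Stoppa proved that, on the mirrors of certain toric threefolds with a generic polarisation, a Bridgeland semistable Lagrangian section of supercritical phase is isomorphic to a special Lagrangian.

We prove an existence theorem for the mirror of every projective toric manifold, for every invariant K\"ahler form, and in \emph{every phase}. An object of nonzero rank which is Bridgeland semistable at large scale, and remains so for nearby complexified K\"ahler classes, is represented by a special Lagrangian integral cycle. This cycle has the same intersection numbers as the object with all SYZ sections. It is obtained by semistable reduction on toric degenerations, and the main step is to show that no volume escapes to the boundary of the mirror.
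\end{abstract}

\maketitle

\section{Introduction}

In Joyce's formulation \cite[Conjecture 3.2]{Joyce}, the Thomas-Yau conjecture \cite{TY} predicts a Bridgeland stability condition on the Fukaya category for which each semistable object has a special Lagrangian representative, possibly immersed or singular. Collins and Yau \cite{CY} suggested testing this on mirrors of toric manifolds. We begin by describing that setting.

Let $X^n$ be a projective toric manifold, with torus $T$, character lattice $M$ and dual lattice $N$. A smooth invariant Hermitian metric on an equivariant $\R$-line bundle is given on the open orbit by a function $\psi$ on $N_\R$, which we call a \emph{smooth potential}. We write $[\psi]$ for the first Chern class and $h_\psi$ for the support function, so that $\psi-h_\psi$ is bounded. Fix an invariant K\"ahler form $\omega$, with convex potential $u$ and momentum polytope $\Delta=\overline{\nabla u(N_\R)}$. The SYZ mirror of $(X,\omega)$ is the almost Calabi-Yau manifold
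\begin{equation*}
\cU=N_\R\times\TT,\quad \TT=M_\R/M,\quad \omega^\vee=\sum_j dx_j\wedge dy_j,\quad \Omega=\bigwedge_j d(\partial_ju+\ii y_j).
\end{equation*}
A line bundle $L$ with potential $f$ has the SYZ section $\cL(f)=\{y=\nabla f(x)\}$. (The convention of \cite{St} differs by $y\mapsto -y$.) This section is special precisely when $f$ solves the deformed Hermitian Yang-Mills (dHYM) equation \cite{LYZ}. Homological mirror symmetry \cite{FLTZ,Kuw} identifies the Fukaya-Seidel category of the mirror with $D^b(X)$, and we always work in $D^b(X)$.

The main theorem of Stoppa \cite{St} concerns toric threefolds with a Hodge class such that $\omega\cdot D^2\geq0$ for all effective divisors $D$, with equality only on extremal rays. Suppose that $L$ has negative slope, that $\omega\cdot c_1(L)^2>\omega^3/3$, and that $[\omega]$ is generic. He shows that if $L^k$ is semistable for large $k$, with respect to a stability condition of \cite{BMSZ} with central charge $-\int_Xe^{-\ii k\omega}\ch$, then its SYZ section can be made special.

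The inequality on $c_1(L)$ says that the phase is supercritical. This is essential to his proof, which ends with the Nakai-Moishezon criterion for the dHYM equation \cite{Chen,CLT}. At subcritical phases the equation has singular solutions even locally \cite{WY,MS}. We therefore look for special Lagrangians among integral currents, as in the programme of Y.~Li \cite{YLi}.

A \emph{Lagrangian cycle} is a locally integral $n$-current $\cC$ in $\cU$, with $\partial\cC=0$, whose tangent planes are almost everywhere Lagrangian. On such planes $|\Omega|$ is the volume element of the K\"ahler metric rescaled by $(\det D^2u)^{1/n}$. The corresponding mass is
\begin{equation*}
\Vol(\cC)=\sup\{|\cC(g\,\Omega)| : g\in C^\infty_c(\cU,\C),\ |g|\leq1\}.
\end{equation*}
The cycle is \emph{special} if, for a constant $\hat\theta$, the form $e^{-\ii\hat\theta}\Omega$ is positive on almost all its oriented tangent planes.

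For a smooth potential $\psi$, put $\pi_\psi(x,y)=y+\nabla\psi(x)\in\TT$ and $dy=dy_1\wedge\dots\wedge dy_n$. Since $\pm D^2\psi$ is bounded by a multiple of $D^2u$, the form $\pi_\psi^*dy$ is bounded in the rescaled metric. So if $\Vol(\cC)<\infty$, then $g\mapsto\cC(\pi_\psi^*(g\,dy))$ is a finite signed measure $\pi_{\psi*}\cC$ on $\TT$. Its density at $y$ is the intersection number of $\cC$ with the translate by $y$ of the section $\cL(-\psi)$.

\begin{defn}\label{RepDef}
Write $E\in D^b(X)$ as a bounded complex of sums of line bundles $L_a$, and choose potentials $f_a$ for them. Put $I(E,\psi)=\sum_a\pm\pi_{\psi*}\cL(f_a)$, with signs given by the degrees. A Lagrangian cycle $\cC$ \emph{represents} $E$ if $\Vol(\cC)<\infty$ and $\pi_{\psi*}\cC=I(E,\psi)$ for every smooth potential $\psi$.
\end{defn}

The measure $I(E,\psi)$ does not depend on the choices, see \eqref{DH}. Let $\cK(X)\subset H^2(X,\C)$ be the set of classes with K\"ahler imaginary part. Let $F_k\colon X\to X$ be the toric Frobenius map, which extends $t\mapsto t^k$. As $F_k^*L=L^k$, the functor $F_k^*$ extends the scaling of \cite{St} to all objects.

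\begin{thm}[Proposition \ref{ToricProp} and Theorem \ref{MainThm}]\label{MainIntro}
Let $X$ be a projective toric manifold of any dimension $n$, and let $\omega$ be any invariant K\"ahler form.
\begin{enumerate}
\item[$(i)$] For $\beta\in\cK(X)$ and $k$ large, locally uniformly in $\beta$, there is a stability condition $\sigma_{k\beta}$ on $D^b(X)$ with central charge $Z_{k\beta}=-\int_Xe^{-k\beta}\ch$.
\item[$(ii)$] Let $E\in D^b(X)$ have nonzero rank. Suppose that there are a neighbourhood $U$ of $\ii[\omega]$ and an integer $k_0$ such that $F_k^*E$ is $\sigma_{k\beta}$-semistable for all $\beta\in U$ and $k\geq k_0$. Then $E$ is represented by a \emph{special} Lagrangian cycle $\cC$ in $\cU$, and $\int_\cC\Omega=-\ii^nZ_{\ii\omega}(E)$.
\item[$(iii)$] There is a closed, nowhere dense cone $\cW\subset\cK(X)$, depending only on $X$, with the following property. If $L$ is a line bundle, $L^k$ is $\sigma_{\ii k\omega}$-semistable for all large $k$, and $\ii[\omega]-c_1(L)\notin\cW$, then $L$ is represented by a special Lagrangian cycle.
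\end{enumerate}
\end{thm}

\begin{exm}
On a product of projective spaces all line bundles are semistable and $\cW=\emptyset$, by Proposition \ref{ProjProp}. So every line bundle is represented by a special Lagrangian cycle, for every invariant K\"ahler form. An example is $\olo(1,-1)$ on $\PP^1\times\PP^2$ with $[\omega]=c_1(\olo(1,1))$. Its phase $-\pi/4$ is subcritical, and $\omega$ need not be a product.
\end{exm}

\begin{rmk} We compare Theorem \ref{MainIntro} with \cite{St} and record its limits.
\begin{enumerate}
\item The restrictions on the dimension, on effective divisors, on the slope and on the phase are removed. The K\"ahler class may be irrational, and $E$ need not be a line bundle.
\item In the range covered by \cite{St} the conclusion there is stronger, as it gives a smooth section, and a single large $k$ is used. Our cycle is calibrated, hence smooth outside a closed subset of Hausdorff dimension at most $n-2$ \cite{Alm}, but we do not claim that it is a graph. We identify it with $E$ only in the sense of Definition \ref{RepDef}, and do not make it an object of a Fukaya category.
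\item The conclusion is a real constraint. Suppose a special cycle $\cC$ represents $L$. On a Lagrangian plane, the derivative of $\log|\Omega|$ along $u+t\psi$ is $\operatorname{tr}(SD^2\psi)$ for a matrix $0\leq S\leq(D^2u)^{-1}$. For a toric divisor $D=\{s=0\}$, use the potentials in the class of $D$ defined by $\log(|s|^2+\varepsilon)$. The negative parts of their curvatures are bounded and tend to zero off $D$. Differentiating the period of $\cC$ and letting $\varepsilon\to0$ gives
\begin{equation*}
\Rea\Big(e^{-\ii\hat\theta}\int_D(\omega+\ii c_1(L))^{n-1}\Big)\geq0.
\end{equation*}
In the supercritical range this is dHYM-semipositivity along $D$.
\item The set $\cW$ is the boundary of the locus of asymptotically semistable classes, and plays the role of the walls excluded in \cite{St}. We leave open whether $(iii)$ holds on $\cW$.
\item Part $(i)$ is a variant of C.~Li's construction \cite{CLi,LLL,GRRZ}. Exact large volume charges on threefolds with trivial canonical bundle are the subject of \cite{OAI}. Our central charge is the one used in \cite{St}. We do not compare the slicings with those of \cite{BMSZ}; see \cite{CF} for the relation of Li's construction to tilting.
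\end{enumerate}
\end{rmk}

\begin{rmk}
On surfaces, large scale stability of line bundles is matched with the dHYM equation by Stoppa \cite{St0}, Fan \cite{Fan} and M\"akel\"a \cite{Mak}. Fan \cite{FanP} treats certain product Landau-Ginzburg models. Our proof does not use the dHYM equation. The idea that semistable models over a degeneration should approximate special Lagrangians belongs to the programme of Haiden, Katzarkov, Kontsevich and Pandit, see \cite[Section 3.5]{HKKP}. The function $S$ in Section \ref{BoundarySec} is an algebraic analogue of the optimal value of Solomon's functional, on which see \cite{YLi}. The cycles of Section \ref{CycleSec} are modelled on the characteristic cycles of the coherent-constructible correspondence \cite{FLTZ}. Toric Frobenius maps are applied to stability in \cite{BMSZ}.
\end{rmk}

Section \ref{StabSec} constructs the stability conditions, with estimates that depend only on the dimension. Section \ref{DegSec} performs semistable reduction on toric degenerations approximating $\omega$. Its main result, Proposition \ref{TightProp}, shows that little mass lies near the toric boundary. Section \ref{MainSec} turns semistable models into Lagrangian cycles and passes to the limit.

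\section{Some stability conditions on toric manifolds}\label{StabSec}

\subsection{Masses}
Functors are derived, and stability conditions have the support property. Let $\sigma=(Z,\cP)$, and let $E$ have Harder-Narasimhan (HN) factors $A_j$ of phases $\phi_j$, the extreme ones being $\phi^\pm(E)$. Put
\begin{equation*}
m(E)=\sum_j|Z(A_j)|,\qquad r_t(E)=\sum_{t<\phi_j\leq t+1}|Z(A_j)|\sin\pi(\phi_j-t).
\end{equation*}
Thus $r_t(E)$ is the value at $H^0(E)$ of a nonnegative additive function on the heart $\cP(t,t+1]$. Hence $r_t$ is subadditive in exact triangles. So is the mass $m=\frac\pi2\int r_t\,dt$ (compare \cite{Ikeda}). If the phases of $E$ lie within $\varepsilon<1/2$ of $\phi$, then $m(E)\cos\pi\varepsilon\leq\Rea(e^{-\ii\pi\phi}Z(E))$.

For small $\varepsilon$, call an exact functor $\Phi$ \emph{$\varepsilon$-isometric} from $\sigma$ to $\sigma'$ if
\begin{equation*}
\Phi\cP(\phi)\subset\cP'[\phi-\varepsilon,\phi+\varepsilon],\qquad|Z'(\Phi E)-Z(E)|\leq\varepsilon\,m(E)
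\end{equation*}
for all $\phi$ and $E$. Then $m'(\Phi E)\leq(1+O(\varepsilon))m(E)$. If $\Phi$ kills no nonzero object, it changes $\phi^\pm$ by at most $\varepsilon$, as one sees by applying it to the first and last steps of the HN filtration. When $\Phi$ is the identity we call $\sigma,\sigma'$ \emph{$\varepsilon$-close}. This relation is symmetric up to a constant factor. We use two known results.
\begin{enumerate}
\item[(D)] If $|Z'-Z|\leq\varepsilon m$, with $\varepsilon$ below an absolute constant, then $Z'$ is the central charge of a stability condition $O(\varepsilon)$-close to $\sigma$. Stability conditions with equal central charges and slicings at distance less than $1$ coincide \cite[Theorem 7.1, Lemma 6.4]{Br}.
\item[(R)] Let $Y$ be a closed subscheme of a projective manifold, and suppose $\olo_Y\otimes\cP(\phi)\subset\cP[\phi,\infty)$ for all $\phi$. Then $\sigma$ \emph{restricts} to $Y$: the objects of $D^b(Y)$ with semistable pushforward define a stability condition. See \cite[Corollary 2.2.2]{Pol}, and \cite[Section 3, Appendix A]{LLL} for singular $Y$.
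\end{enumerate}

\subsection{Products of projective spaces}
Let $\PP=\prod_{j=1}^r\PP^{N_j}$, with hyperplane classes $H_j$. Let $\HH$ be the upper half plane with its hyperbolic metric. We identify $z\in\HH^r$ with $\sum z_jH_j$.

\begin{prop}\label{ProjProp}
For each $z\in\HH^r$ there is a stability condition $\sigma_z$ on $\PP$ with central charge $-\int e^{-z}\ch$, invariant under $\operatorname{Aut}^0(\PP)$, with the following properties. The constants depend only on $\PP$.
\begin{enumerate}
\item[$(i)$] $\sigma_{z+a}=\sigma_z\otimes\olo(a)$ for $a\in\Z^r$.
\item[$(ii)$] $|\int H^ae^{-z}\ch(E)|\leq C\prod_j(\Imm z_j)^{-a_j}\,m(E)$. If $z,z'$ are at a small hyperbolic distance $d$, then $\sigma_z,\sigma_{z'}$ are $Cd$-close.
\item[$(iii)$] Suppose $\olo_Y$ has a finite resolution $\dots\to\bigoplus\olo(-a)\to\olo$ in which all ratios $|a_j|/\Imm z_j$ are small. Then $\sigma_z$ restricts to $Y$.
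\item[$(iv)$] Let $\PP'=\prod\PP^{N_j'}$. If $A\in\cP_z(\phi)$, then $A\boxtimes\olo_{\PP'}$ is $\sigma_{z,z'}$-semistable of phase $\phi-\sum_jN_j'(1-\frac1\pi\arg z_j')$. Here $\PP$ may be a point, with $\C\in\cP(1)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $J$ be an elliptic curve. We first work on a power $J^N$, with $H_j$ the fibre classes and with the lattice of the numbers $H_{j_1}\cdots H_{j_s}\ch_{N-s}$. There, points are always stable of a common phase, and a stability condition is determined by this phase and its central charge. Write $\sigma_z$ for the one with charge $Z_z=-\int e^{-z}\ch$ and points of phase $1$, when it exists. It exists for $z=(\ii,\dots,\ii)$. These results of \cite{FLZ,Liu,LMPSZ} are collected in \cite[Theorems 5.1, 5.2]{CLi}.

Tensoring by $\olo(H_j)$ replaces $z_j$ by $z_j+1$. Multiplication by an integer $c$ on the $j$th factor induces stability conditions in both directions, by the proof of \cite[Lemma 5.3]{CLi}. This replaces $z_j$ by $c^{\pm2}z_j$, and the pushforward and pullback preserve semistability and phases. These operations preserve the inequality in $(ii)$, which holds at $(\ii,\dots,\ii)$ by the support property. They generate a group with dense orbits in $\HH^N$. By (D) and uniqueness, $\sigma_z$ exists for all $z$ and satisfies $(i)$ and $(ii)$.

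For $\Imm w$ large, $\sigma_{z,w}$ restricts to $J^N\times\{0\}$ by (R), and the restriction is $\sigma_z$ by uniqueness. Multiplication maps on the last factor then show that $A\boxtimes\olo_0\in\cP_{z,w}(\phi)$ for all $w\in\HH$. The Fourier-Mukai transform $\Phi$ on the last factor satisfies $Z_{z,w}\circ\Phi=-wZ_{z,-1/w}$. By uniqueness it preserves semistability and shifts phases by a constant. So $A\boxtimes\olo_J$ is semistable of phase $\phi-c$, with $c$ independent of $A$. When $A$ is a point, the nonzero maps $\olo_0[-1]\to\olo_J$ and $\olo_J\to\olo_0$ give $0\leq c\leq1$. Hence $c=1-\frac1\pi\arg w$, and $(iv)$ follows on $J^N$ by induction.

Now $\PP$ is the quotient of $J^{\dim\PP}$ by sign changes and by permutations within each block. Every stability condition invariant under this group descends to $\PP$, an object being semistable when its pullback is \cite{CLi}, \cite[Section 3]{GRRZ}. By uniqueness this applies to the pullback of $z$. Properties $(i)$, $(ii)$, $(iv)$ are inherited, and $(iii)$ follows from $(i)$, $(ii)$ and (R). Connected groups act trivially by \cite[Theorem 3.5.1]{Pol}.
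\end{proof}

\begin{lemma}\label{CompLem}
Let $Y$ be a projective manifold, with an embedding $\iota\colon Y\to\PP$ and a finite map $f\colon Y\to\PP'$. Suppose $\iota^*z=f^*z'$. As $k\to\infty$, the functor $f_*$ is $o(1)$-isometric from $\sigma_{kz}|_Y$ to $\sigma_{kz'}$, locally uniformly in $(z,z')$. On $\PP$, the functor $F_{q*}$ is $o(1)$-isometric from $\sigma_{qkz}$ to $\sigma_{kz}$, uniformly in $q\geq1$.
\end{lemma}

\begin{proof}
Fix a small $\delta>0$ and embed $Y$ in $\PP\times\PP'$ by $g=(\iota,f)$. Consider
\begin{equation*}
\gamma=\big((1-t)\Rea z+(\ii-w)\Imm z,\ t\Rea z'+w\Imm z'\big)
\end{equation*}
for $0\leq t\leq1$, $|\Rea w|\leq\delta$ and $\delta^2\leq\Imm w\leq1-\delta^2$. For large $k$ all the $\sigma_{k\gamma}$ restrict to $Y$. Since $g^*\gamma$ is constant, the restrictions have the same central charge. By (D) they are all equal to one stability condition $\tau$.

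Let $E\in\cP_\tau(\phi)$ and set $t=0$. We have
\begin{align*}
\Hom(A,\iota_*E)&=\Hom(A\boxtimes\olo,g_*E),\\
\Hom(\iota_*E,A)&=\Hom(g_*E,A\boxtimes K_{\PP'}[\dim\PP']).
\end{align*}
Use the first identity at $w=-\delta+\ii\delta^2$ and the second at $w=\delta+\ii\delta^2$, with $A$ semistable. By Proposition \ref{ProjProp}$(iv)$, the phase of the box product is within $O(\delta)$ of that of $A$. Moreover the first component of $\gamma$ is within hyperbolic distance $O(\delta)$ of $z$. So the $\sigma_{kz}$-phases of $\iota_*E$ are $\phi+O(\delta)$. The symmetric argument at $t=1$ gives the same for the $\sigma_{kz'}$-phases of $f_*E$. This proves the condition on phases.

By Riemann-Roch and Proposition \ref{ProjProp}$(ii)$, each of the two central charges differs from $-\int_Ye^{-k\iota^*z}\ch(E)\td(Y)$ by $O(1/k)$ times the corresponding mass. For semistable $E$ both masses are at most twice the moduli of the charges. This proves the condition on charges.

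For $F_q$, take $Y=\PP$ and parameters $(qz,z)$. The graph of $F_q$ is the flat pullback of the diagonal under $F_q\times\mathrm{id}$. It therefore has a resolution with twists $(qa,b)$, where $a,b$ are bounded. So all the estimates are uniform in $q$.
\end{proof}

\subsection{Toric manifolds}
Let $Y^d$ be a projective toric manifold. Embed it equivariantly in some $\PP$, using line bundles that generate its nef cone and its Picard group. Then $H^*(\PP)\to H^*(Y)$ is onto, and every $\beta\in\cK(Y)$ is the pullback of some $z$. By Proposition \ref{ProjProp}$(ii)$ and (D), for large real $k$ the restriction of $\sigma_{kz}$ is $O(1/k)$-close to a stability condition $\sigma_{k\beta}$ with charge $-\int_Ye^{-k\beta}\ch$. By Lemma \ref{CompLem} and (D), two choices give the same $\sigma_{k\beta}$ for large $k$. We write $\alpha\leq\alpha'$ if $\alpha'-\alpha$ is nef.

\begin{prop}\label{ToricProp}
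The following hold for large $k$, locally uniformly in $\beta,\beta'$.
\begin{enumerate}
\item[$(a)$] $\sigma_{k\beta}$ is torus-invariant, and $\sigma_{k\beta+c_1(\Theta)}=\sigma_{k\beta}\otimes\Theta$ for line bundles $\Theta$ with $c_1(\Theta)=O(k)$. If $\beta'$ is near $\beta$, then $\sigma_{k\beta},\sigma_{k\beta'}$ are $O(|\beta-\beta'|)$-close.
\item[$(b)$] For a finite map $f\colon Y'\to Y$ of toric manifolds, $f_*$ is $o(1)$-isometric from $\sigma_{kf^*\beta}$ to $\sigma_{k\beta}$. For $f=F_q$ this is uniform in $q$.
\item[$(c)$] There is $\varepsilon_0>0$, depending only on $d$, such that $\sigma_{k\beta},\sigma_{k\beta'}$ are $\frac1{10}$-close whenever the real and imaginary parts of $\beta'-\beta$ lie between $\pm\varepsilon_0\Imm\beta$.
\item[$(d)$] For each $\Lambda$ there is $C$, depending only on $\Lambda$ and $d$, such that
\begin{align*}
m_{k\beta}(\olo_Y)&\leq Ck^d(\Imm\beta)^d&&\text{if }\pm\Rea\beta\leq\Lambda\Imm\beta,\\
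\dim H^*(Y,E\otimes\Theta)&\leq C\,m_{\ii k\alpha}(E)&&\text{if }\pm c_1(\Theta)\leq\Lambda k\alpha.
\end{align*}
In the second line $\alpha$ is a fixed rational ample class, $k$ is sufficiently divisible, and $E\in D^b(Y)$ is arbitrary.
\end{enumerate}
\end{prop}

\begin{proof}
Parts $(a)$ and $(b)$ follow from the construction and Lemma \ref{CompLem}.

For $(c)$, by $(a)$ we may take $\beta,\beta'$ rational, $k$ divisible and $\beta=\ii\alpha$. The four classes
\begin{equation*}
\alpha\pm(2\varepsilon_0)^{-1}\Rea(\beta'-\beta),\qquad\alpha\pm(2\varepsilon_0)^{-1}\Imm(\beta'-\beta)
\end{equation*}
are ample. A multiple of each is the pullback of the hyperplane class under a finite map to $\PP^d$. We obtain a finite map $f\colon Y\to(\PP^d)^4$ with $\beta=f^*z$ and $\beta'=f^*z'$, where $z,z'$ are at hyperbolic distance $O(\varepsilon_0)$. Now use $(b)$ and Proposition \ref{ProjProp}$(ii)$ on $(\PP^d)^4$, noting that $f_*$ kills no nonzero object.

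For $(d)$, a number of applications of $(c)$ depending only on $\Lambda$ and $d$ reduces us to $\Theta=\olo$ and $\beta=\ii\alpha$ with $\alpha$ rational. Choose a finite map $f\colon Y\to\PP^d$ with $f^*H$ proportional to $\alpha$. The bundle $f_*\olo_Y$ has finite left and right resolutions by sums of line bundles, whose phases tend to $1-d/2$. So the phases of $\olo_Y$ tend to $1-d/2$, and $m(\olo_Y)\leq2|Z(\olo_Y)|$.

Next fix a large integer $k_1$, depending only on $d$. On $\PP^d$ the mass-Hom bound of \cite[Theorem 1.3]{LLL} gives $\dim H^0(G)\leq C'm_{\ii k_1}(G)$ for all $G$. A semistable $G$ has cohomology in boundedly many degrees, by Serre duality and semistability of line bundles. Hence $\dim H^*(G)\leq C''m_{\ii k_1}(G)$ for all $G$. Apply this to $G=F_{q*}f_*E$, where $k\alpha=qk_1f^*H$, and use $(b)$.
\end{proof}

Let $\cS\subset\cK(X)$ be the set of $\beta$ such that $\phi^+(\olo_X)-\phi^-(\olo_X)\to0$ for $\sigma_{k\beta}$ as $k\to\infty$. By Proposition \ref{ToricProp}$(a)$ it is a closed cone, and the convergence is uniform on its compact subsets. We define $\cW$ to be the boundary of $\cS$ in $\cK(X)$.

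\begin{lemma}\label{RankOneLem}
For large $k$, the sheaf $\olo_X$ is $\sigma_{k\beta}$-semistable for all $\beta$ in a given compact subset of $\cS\setminus\cW$.
\end{lemma}

\begin{proof}
Suppose $A\to\olo_X\to B$ is a nontrivial HN truncation at some $\beta_1$. On a ball of fixed radius about $\beta_1$, contained in $\cS$, the phases of all three objects lie in an interval of length $1/2$. There $\phi^+(A)\leq\phi^+(\olo_X)$. So the pluriharmonic function $\arg(Z_{k\beta}(A)/Z_{k\beta}(\olo_X))$ is at most $o(1)$ on the ball, and it is nonnegative at $\beta_1$. By the Borel-Carath\'eodory inequality, $Z_{k\beta}(A)=c(1+o(1))Z_{k\beta}(\olo_X)$ on a smaller ball, for some $c>0$. Comparing the terms of degree $n$ in $\beta$ gives $\rk A>0$. In the same way $\rk B>0$. This contradicts $\rk A+\rk B=1$.
\end{proof}

\section{Toric degenerations}\label{DegSec}

From now on $E$ and $U$ are as in Theorem \ref{MainIntro}$(ii)$.

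Let $\Sigma$ be the fan of $X$. Take a positive integer $\ell$ and a finite rational polyhedral subdivision $\Pi$ of $N_\R$ with recession fan $\Sigma$. The cones over $\ell\Pi\times\{1\}$, together with $\Sigma\times\R_{\leq0}$, define a toric variety $\cX\to\PP^1$ with torus $\tilde T=T\times\C^*$. We call it a \emph{degeneration} if it is smooth and projective. It is a product with fibre $X$ away from the fibre $\cX_0=\sum_vb_vX_v$, whose components are indexed by the vertices of $\Pi$. Each bounded cell $Q$ gives a stratum $X_Q$ of dimension $n-\dim Q$. We write $T[k]$ and $\tilde T[k]$ for the $k$-torsion subgroups.

A \emph{PL potential} is a continuous function $\psi$, rational affine on the cells of $\Pi$. It differs by a bounded amount from a support function $h_\psi$ on $\Sigma$, whose class we denote by $[\psi]$. It defines an equivariant $\Q$-line bundle $\olo(\psi)$ on $\cX$, with support function $\ell\psi(\xi/\ell)$ at $(\xi,1)$ and $h_\psi(\xi)$ at $(\xi,t)$ for $t\leq0$. This bundle is nef if $\psi$ is convex and $\psi\geq h_\psi$. For bounded $\psi$ it is given by the divisor $\ell\sum b_v\psi(v)X_v$.

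A \emph{polarisation} is a PL potential $\hat u$ with $\hat u\geq h_{\hat u}+1$ and $\hat\omega=c_1(\olo(\hat u))$ ample. We call $\psi$ \emph{$\Lambda$-dominated} if $\Lambda\hat u\pm\psi$ are convex and $|\psi-h_\psi|\leq\Lambda$. Then $\pm c_1(\olo(\psi))\leq\Lambda\hat\omega$.

\subsection{Semistable models}
Fix $\cX$. Let $\beta$ range over a compact subset of $\cK(\cX)$ with $\beta|_X\in U$, and let $k$ be large. By (R) and Proposition \ref{ToricProp}$(a)$, $\sigma_{k\beta}$ restricts to $\cX_0$ and to the fibre $\cX_1=X$. By Proposition \ref{ToricProp}$(b)$ and (D), the latter restriction is $\sigma_{k\beta|_X}$. So $G=F_k^*E$ is semistable on $\cX_1$, of some phase $\theta$.

A \emph{model} is an object $\cE\in D^b(\cX)$ together with an isomorphism to the pullback of $G$ on $\cX\setminus\cX_0$. We put $\cE_0=\cE|_{\cX_0}$ and $\cE_v=\cE|_{X_v}$, and measure $\cE_v$ by the stability condition $\sigma_{k\beta|_{X_v}}$. The model is \emph{semistable} if $\cE_0\in\cP(\theta)$. The next proof is a form of Langton's algorithm \cite{Langton,AP}.

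\begin{prop}\label{LangtonProp}
There is a $\tilde T[k]$-equivariant semistable model. For every semistable model,
\begin{align*}
m(\cE_v)&=(1+o(1))\Rea(e^{-\ii\pi\theta}Z(\cE_v)),\\
\sum_vb_v\,m(\cE_v)&=(1+o(1))\,k^n|Z_{\beta|_X}(E)|.
\end{align*}
\end{prop}

\begin{proof}
The object $G$ is $T[k]$-equivariant, so it has an equivariant model $\cE$. Since $c\cX_0\sim c\cX_1$, subadditivity gives
\begin{equation}\label{Growth}
r_t(\cE|_{c\cX_0})\leq r_t(\cE)+r_t(\cE[1])+c\,r_t(G)\qquad(c\geq1).
\end{equation}
Suppose $\phi=\phi^+(\cE_0)>\theta$. Let $A\to\cE_0\to B$ be the triangle on $\cX_0$ in which $A$ is the first HN factor. It is equivariant, because it is functorial and the group is finite and preserves the slicing. Let $\cE'$ be the fibre of $\cE\to B$. Forgetting the group action, the octahedral axiom gives triangles
\begin{equation*}
\cE(-\cX_0)\to\cE'\to A,\qquad B\to\cE'_0\to A.
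\end{equation*}
So passing from $\cE$ to $\cE'$ increases neither $m(\cE_0)$ nor $\phi^+(\cE_0)$.

Repeat this step. By the support property, only finitely many classes of HN factors occur. Suppose $\phi^+$ stays equal to $\phi$ forever. Then the first HN factor of $\cE|_{c\cX_0}$ is an extension of the first $c$ objects $A$. For $t$ slightly below $\phi$, the left side of \eqref{Growth} then grows linearly in $c$ while $r_t(G)=0$, a contradiction. So $\phi^+$ drops, and after finitely many drops $\phi^+\leq\theta$. The same procedure, with $B$ the last HN factor, then achieves $\phi^-\geq\theta$.

For a semistable model, the cone of $\cE_0(-X_v)\to\cE_0$ on $\cX$ has phases in $[\theta,\theta+1+o(1)]$. This cone is $\cE_v\oplus\cE_v[1]$. By Proposition \ref{ToricProp}$(b)$, the phases of $\cE_v$ on $X_v$ are therefore $\theta+o(1)$. Finally $\sum b_vZ(\cE_v)=Z(G)=k^nZ_{\beta|_X}(E)$.
\end{proof}

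\begin{lemma}\label{MaxLem}
Let $\cE$ be a semistable model and $\cE'$ any model. Then
\begin{enumerate}
\item[$(i)$] $|\Imm(e^{-\ii\pi\theta}Z(\cE))|\leq m(\cE')$;
\item[$(ii)$] if $\cE_0'\in\cP[\theta-1,\theta+1]$, then $\Imm(e^{-\ii\pi\theta}Z(\cE'))\leq\Imm(e^{-\ii\pi\theta}Z(\cE))$.
\end{enumerate}
\end{lemma}

\begin{proof}
Twisting a model by $\cX_0$ does not change $\Imm(e^{-\ii\pi\theta}Z)$. For large $c$ the given isomorphisms extend to maps $\cE(-c\cX_0)\to\cE'\to\cE(c\cX_0)$ whose composite is the natural map. The cone of the composite lies in $\cP(\theta)$. So for $t\in\theta+\Z$, the kernel of the induced map on $H^0$ in $\cP(t,t+1]$ has $r_t=0$. It follows that $r_t(\cE(-c\cX_0))\leq r_t(\cE')$. Summing over these $t$ gives $(i)$.

Let $\cG$ be the cone of $\cE'\to\cE(c\cX_0)$. A local equation of $\cX_0$, pulled back from $\PP^1$, acts nilpotently on $\cG$, with cone $\cG_0\in\cP[\theta,\theta+2]$. By nilpotency, some nonzero map from $\cG$ to its last HN factor is killed by this equation, and so factors through $\cG_0$. Hence $\phi^-(\cG)\geq\theta$. Dually, the first HN factor maps nontrivially to $\cG_0[-1]$, so $\phi^+(\cG)\leq\theta+1$. Thus $\Imm(e^{-\ii\pi\theta}Z(\cG))\geq0$, which is $(ii)$.
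\end{proof}

\subsection{Mass near the toric boundary}\label{BoundarySec}
Fix rational support functions $h_1,\dots,h_s$ on $\Sigma$. We require that they include those of the line bundles $L_a$ in a complex for $E$, and that some of them give a basis of $H^2(X,\R)$. The next proposition is where the openness of $U$ and the rank of $E$ matter.

\begin{prop}\label{TightProp}
For all $\Lambda,\eta>0$ there is $\delta>0$ with the following property. Let $\cX$ be any degeneration, with a polarisation $\hat u$ and PL potentials $\tau_1,\dots,\tau_s,\rho$ such that
\begin{enumerate}
\item[$(a)$] $|[\hat u]-[\omega]|\leq\delta$ and $\hat u\leq h_{\hat u}+\Lambda$;
\item[$(b)$] each $\tau_a$ is $\Lambda$-dominated, with support function $h_a$;
\item[$(c)$] $0\leq\rho\leq1$, $\rho+\delta\hat u$ is convex, and $\sum b_v(1-\rho(v))\,\hat\omega^n\cdot X_v\leq\delta$.
\end{enumerate}
Then, for $k$ sufficiently large and divisible, every semistable model for $\beta=\ii\hat\omega$ satisfies
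\begin{equation*}
\sum_vb_v(1-\rho(v))\,m(\cE_v)\leq\eta k^n.
\end{equation*}
\end{prop}

\begin{proof}
We may take $\Lambda$ to be an integer. Constants below depend only on $X,\omega,E,U,\Lambda$, unless we say otherwise.

\emph{Step 1: a bounded function.} Put $W=c_1(\olo(\rho))$ and $V=\sum b_v(1-\rho(v))X_v$, so that $W=\ell(\cX_0-V)$. The $\tau_a$ in the chosen basis define a linear lift $\tau\mapsto\hat\tau$ from $H^2(X,\C)$ to $H^2(\cX,\C)$. Consider
\begin{equation*}
\beta(\tau,w)=\ii\hat\omega+\hat\tau+wW,\qquad\zeta(\tau)=Z_{\ii[\hat u]+\tau}(E).
\end{equation*}
Here $\tau$ lies in a small fixed ball $\mathbb B$, on which $\beta|_X\in U$ and $|\zeta|$ is bounded below, while $|\Rea w|\leq1/\delta$ and $0\leq\Imm w\leq1/(4\delta)$. The class $W+\delta\hat\omega$ is nef, so
\begin{equation}\label{Ample}
\Imm\beta\geq\tfrac12\hat\omega,\qquad\Imm\beta\geq\pm(\Imm w)W.
\end{equation}
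For a fixed $\cX$ we can enlarge this domain slightly across $\Imm w=0$. For a model $\cE$, set
\begin{equation*}
H_\cE(\tau,w)=w+\frac{Z_{k\beta(\tau,w)}(\cE)}{\ell k^{n+1}\zeta(\tau)}.
\end{equation*}
Then $\zeta H_\cE$ is a polynomial of degree at most $n+1$, and
\begin{equation}\label{Deriv}
\zeta\,\partial_wH_\cE=k^{-n}\sum_vb_v(1-\rho(v))\,Z_{k\beta}(\cE_v).
\end{equation}
The right side has degree at most $n$. Its part of degree $n$ in $\tau$ is $-\rk(E)\,V\cdot(-\hat\tau)^n/n!$. By $(b)$ and $(c)$, the coefficients of this part are $O(\delta)$.

Define $S(\tau,w)=\Imm H_\cE(\tau,w)$, where $\cE$ is a semistable model at $\beta(\tau,w)$. By Lemma \ref{MaxLem}$(ii)$ this does not depend on $\cE$. Twisting models by vertical divisors shows that
\begin{equation}\label{Periodic}
S(\tau,w+t)=S(\tau,w)\quad\text{if $t\in\R$ and $ktW$ is integral.}
\end{equation}
We claim that
\begin{equation}\label{SBound}
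|S(\tau,w)|\leq C(1+|\Imm w|).
\end{equation}
A monomial map $L_a\to L_b$ of weight $\mu$ satisfies $\mu\leq h_b-h_a\leq\tau_b-\tau_a+2\Lambda$ on $N_\R$. So the complex $F_k^*E$ extends to a model whose terms are the $\olo(k\tau_a+2k\Lambda d_a)$, where $d_a$ is the degree in which $L_a$ occurs. Twist this model by the integral part of $k(\Rea w)W$. By \eqref{Ample} and Proposition \ref{ToricProp}$(a),(d)$, its mass is at most $Ck^{n+1}(\Imm\beta)^{n+1}$. By $(a)$ we have $(\Imm\beta)^{n+1}\leq C\ell$ at $\Imm w=0$. Its derivative in $\Imm w$ is
\begin{equation*}
(n+1)W\cdot(\Imm\beta)^n\leq(n+1)\ell\,\cX_0\cdot(\Imm\beta)^n\leq C\ell.
\end{equation*}
Lemma \ref{MaxLem}$(i)$ now gives \eqref{SBound}.

\emph{Step 2: supporting functions.} Let $\cE$ be semistable at $(\tau_0,w_0)$. By Lemma \ref{MaxLem}$(ii)$, we have $\Imm H_\cE\leq S$ wherever the stability condition is $\frac1{10}$-close to the one at $(\tau_0,w_0)$. Equality holds at $(\tau_0,w_0)$. By \eqref{Ample} and Proposition \ref{ToricProp}$(c)$, the inequality holds on the part of the domain where
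\begin{equation}\label{Polydisc}
|\tau-\tau_0|<\varepsilon_1,\qquad|w-w_0|<\varepsilon_1\Imm w_0,
\end{equation}
with $\varepsilon_1$ independent of $\cX$. For fixed $\cX$, by Proposition \ref{ToricProp}$(a)$, it also holds on a ball of radius independent of $k$, even if $\Imm w_0\leq0$.

Add a real constant to $H_\cE$ to make it imaginary at $(\tau_0,w_0)$, and call the result a \emph{supporting function} of $S$. By \eqref{SBound} and the Borel-Carath\'eodory inequality, supporting functions and their derivatives are bounded on smaller neighbourhoods. So the functions $S$ are locally uniformly Lipschitz. They are plurisubharmonic, since at every point they have a pluriharmonic minorant which touches them. In each limit below, a subsequence of the functions converges locally uniformly. At any given point, a further subsequence of supporting functions converges to a supporting function of the limit.

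\emph{Step 3: limits.} Suppose the proposition fails for a sequence of data with $\delta\to0$. For each member, let $k\to\infty$ through values where the conclusion fails. By \eqref{Periodic}, the limit $S_\delta$ is independent of $\Rea w$. Hence it is convex in $\Imm w$. By \eqref{Deriv} and Proposition \ref{LangtonProp}, it has a supporting function at $(0,0)$ with $\Rea\partial_wH(0,0)\geq\eta/|\zeta(0)|$. So $t\mapsto S_\delta(0,\ii t)$ has slope at least $\eta/|\zeta(0)|$ for $t>0$.

Next let $\delta\to0$, using the uniform bounds \eqref{SBound} and \eqref{Polydisc}. We obtain a function $S_0$ on $\mathbb B\times\HH$, and now $\zeta(\tau)=Z_{\ii\omega+\tau}(E)$. For the supporting functions of $S_0$, the polynomial $\zeta\,\partial_wH$ has no term of degree $n$ in $\tau$.

The functions $S_0(\tau,cw)/c$, for $c\geq1$, have the same properties. By convexity they converge, as $c\to\infty$, to a function $a(\tau)\Imm w$ with $a(0)>0$. This limit is plurisubharmonic and is killed by $\partial_w\partial_{\bar w}$. Positivity of its Levi form therefore forces the mixed derivatives $\partial_w\partial_{\bar\tau}$ to vanish. Thus $a$ is constant, much as a generic Lelong number is constant along a divisor.

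Let $H$ be a supporting function of the limit at $(0,\ii)$. Then $\Imm(H-aw)$ has a local maximum there, so $H-aw$ is constant. Hence $\zeta\,\partial_wH=a\zeta$. The left side has no term of degree $n$ in $\tau$. The right side has one, since $a>0$ and $\rk E\neq0$. This is a contradiction.
\end{proof}

\subsection{Approximating the K\"ahler form}\label{ApproxSec}
Adding an affine function to $u$, we may assume that $0$ is interior to $\Delta$ and that $u\geq h_u+2$. We now make four choices, in this order.
\begin{enumerate}
\item Smooth potentials $\psi_1,\psi_2,\dots$ with rational support functions, the first $s$ of these being $h_1,\dots,h_s$. We require the sequence to be dense among smooth potentials for the seminorm $\sup|\nabla\psi|+\sup|D^2\psi|_{D^2u}$.
\item Integers $\Lambda_a'>\sup|\psi_a-h_{\psi_a}|$ such that $u\pm\psi_a/\Lambda_a'$ are K\"ahler. Put $\Lambda_a=2^{a+3}\Lambda_a'$ and $\Lambda_0=1+\sup(u-h_u)$. Let $C_a$ be the constant of Proposition \ref{ToricProp}$(d)$ for $\Lambda_a+2$ and dimension $n$.
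\item Numbers $\eta_i>0$ with $\sum_i\sum_{a\leq i}2^{i+1}C_a\eta_i\leq1$. Let $\delta_i\to0$ be rational numbers given by Proposition \ref{TightProp} for $\eta_i$ and $\Lambda=\max(\Lambda_0,\dots,\Lambda_s)$.
\item Cutoffs $\rho_i=\varphi_i(u)$, where $\varphi_i$ is smooth, convex and eventually zero, with $\varphi_i(\min u)=1$ and $-\delta_i/8\leq\varphi_i'\leq0$. We take $|\varphi_i'|$ so small that $\int_X(1-\rho_i)\omega^n<\delta_i$.
\end{enumerate}
The $\rho_i$ have compact support and tend to $1$ pointwise, and each $u+4\rho_i/\delta_i$ is K\"ahler.

\begin{lemma}\label{ApproxLem}
Fix $j\geq s$ and a closed cube $\Gamma\subset N_\R$ whose interior contains the supports of $\rho_1,\dots,\rho_j$. For all sufficiently large and divisible $\ell$ there is a degeneration, with a polarisation $u_\ell$ and PL potentials $\psi_{a,\ell},\rho_{i,\ell}$ for $a,i\leq j$, such that:
\begin{enumerate}
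\item[$(i)$] $\psi_{a,\ell}$ is $\Lambda_a$-dominated with support function $h_{\psi_a}$, and $\rho_{i,\ell}\to\rho_i$ uniformly. The hypotheses of Proposition \ref{TightProp} hold for $\rho_{i,\ell}$ and $\delta_i$.
\item[$(ii)$] Near $\Gamma$ we have $\Pi=\ell^{-1}\cT$, for a fixed triangulation $\cT$ periodic under a finite index sublattice of $N$.
\item[$(iii)$] Near $\ell\Gamma$, the affine pieces of $\ell^2u_\ell(\cdot/\ell)$ and $\ell^2\psi_{a,\ell}(\cdot/\ell)$ have denominators bounded independently of $\ell$. Near $\Gamma$ we have $\nabla\psi_{a,\ell}=\nabla\psi_a+O(1/\ell)$ and $\nabla u_\ell=\nabla u'+O(1/\ell)$, for a smooth function $u'$.
\end{enumerate}
The class $[u_\ell]$ is independent of $\ell$. We can take it arbitrarily close to $[\omega]$, with $u'$ arbitrarily close to $u$ in $C^2(\Gamma)$.
\end{lemma}

\begin{proof}
After a small perturbation we may assume that $h_u$ is rational. Fix a cube $\Gamma'$ containing $\Gamma$ in its interior. For a K\"ahler potential $f$, with rational polytope $\Delta_f$ and Legendre transform $f^*$, put
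\begin{equation*}
\{f\}_\ell(x)=\max_{\mu\in M\cap\ell\Delta_f}\big(\ell^{-1}\langle\mu,x\rangle-\ell^{-2}\lceil\ell^2f^*(\mu/\ell)\rceil\big).
\end{equation*}
Each point of $\Delta_f$ is a convex combination of points $\mu/\ell$ at distance $O(1/\ell)$, and $f^*$ is continuous on $\Delta_f$. So $\{f\}_\ell\to f$ uniformly. For $x\in\Gamma'$, strict convexity of $f^*$ shows that a maximising $\mu$ satisfies $\mu/\ell=\nabla f(x)+O(1/\ell)$. So over $\Gamma'$ the creases of $\{f\}_\ell$ lie in the hyperplanes $\langle\mu,\ell x\rangle\in\Z$, $0<|\mu|\leq R$. One $R$ serves for the finitely many $f$ used below.

The cells of the arrangement $\langle\mu,\xi\rangle\in\Z$, $0<|\mu|\leq R$, are the domains of linearity of a convex function, namely the sum of the piecewise linear interpolations of the $\langle\mu,\xi\rangle^2$. Resolve the cones over these cells by star subdivisions. Do so periodically, for a sublattice so sparse that the translates of each star are disjoint, and lower the function slightly at each new vertex. We obtain $\cT$, and a rational convex function $\vartheta$ whose domains of linearity are its cells. It differs from a quadratic form by a periodic function.

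Let $\vartheta_\ell$ be the maximum of $h_u-c$ and of those affine pieces of $\varepsilon\ell^{-2}\vartheta(\ell x)$ whose cells meet $\Gamma'$. For fixed rational $\varepsilon$ small and $c$ large, $\vartheta_\ell$ is convex and equals $\varepsilon\ell^{-2}\vartheta(\ell x)$ on $\Gamma'$. Also $\vartheta_\ell-h_u$ is bounded uniformly in $\ell$.

Write $f_a^\pm=\{u\pm\psi_a/\Lambda_a'\}_\ell$ and $g_i=\{u+4\rho_i/\delta_i\}_\ell$, and set
\begin{equation*}
\psi_{a,\ell}=\tfrac12\Lambda_a'(f_a^+-f_a^-),\qquad\rho_{i,\ell}=\tfrac14\delta_i(g_i-\{u\}_\ell).
\end{equation*}
Compose $\rho_{i,\ell}$ with an affine contraction tending to the identity, so that its values lie in $[0,1]$. Let $u_\ell$ be the convex combination which gives weight $2^{-a-2}$ to $\frac12(f_a^++f_a^-)$, small fixed rational weights to the $g_i$ and to $\vartheta_\ell$, and the remaining weight, at least $1/2$, to $\{u\}_\ell$.

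The domains of linearity of $u_\ell$ satisfy $(ii)$ and define a toric variety on which $\olo(u_\ell)$ is ample. Take a projective toric resolution which leaves smooth cones unchanged. Restore ampleness by subtracting a small exceptional divisor, so small that the new potential minus half the old one is convex. Nothing changes near $\Gamma$. The convexity conditions and $(iii)$ hold by construction. The last inequality in Proposition \ref{TightProp}$(c)$ follows from choice (4) and the weak convergence of real Monge-Amp\`ere measures on the interior of $\Gamma$.
\end{proof}

For a vertex $v\in\Gamma$, put $\omega_v=\ell\,c_1(\olo(u_\ell))|_{X_v}$. By $(ii)$ and $(iii)$, the $T$-varieties $X_v$, together with $\omega_v$ and the classes $\ell\,c_1(\olo(\psi_{a,\ell}))|_{X_v}$, belong to a \emph{finite list} independent of $\ell$.

\section{Main result on toric manifolds}\label{MainSec}

\subsection{Lagrangian cycles from equivariant classes}\label{CycleSec}
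We keep the data of Lemma \ref{ApproxLem}. Let $p$ be a large and divisible integer, independent of $\ell$, and put $\nu=p\ell$. Then $\olo(\nu u_\ell)$ and $\olo(\nu\psi_{a,\ell})$ are honest equivariant line bundles on the toric open set defined by the cells near $\Gamma$.

Let $Y$ be a stratum $X_Q$, or a product of projective spaces with a linear $T$-action. Then $K^T(Y)$ is a free $\Z[M]$-module, generated by line bundles, with perfect Euler pairing. Reducing its coefficients gives $K^{T[\nu]}(Y)$ and $K(Y)$; see \cite[Chapter 5]{CG}. Fix a basis $\gamma_1,\gamma_2,\dots$. For a class $\gamma=\sum n_{b,\mu}e^\mu\gamma_b\in K^{T[\nu]}(Y)$, where $\mu\in M/\nu M$, and a function $g\colon\TT\to\C$, define
\begin{equation*}
\|\gamma\|=\sum|n_{b,\mu}|,\qquad\gamma[g]=\sum n_{b,\mu}\,g(\mu/\nu)\,\gamma_b\in K(Y)\otimes\C.
\end{equation*}
A fixed $\Z[M]$-linear map $\Phi$ between such modules moves weights by a bounded amount. So for Lipschitz $g$,
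\begin{equation}\label{Commute}
\Phi(\gamma)[g]=\Phi(\gamma[g])+O(\nu^{-1}\operatorname{Lip}(g)\|\gamma\|).
\end{equation}

\begin{lemma}\label{LocalLem}
Let $(Y,\alpha)$ be one of the pairs $(X_v,\omega_v)$, and let $m$ be the mass for $\sigma_{\ii p\alpha}$. For every $T[\nu]$-equivariant $\cF\in D^b(Y)$ we have $\|\cF\|\leq Cm(\cF)$. For $\xi\in H^{2d}(Y)$ and $|g|\leq1$,
\begin{equation*}
\Big|\int_Y\xi\,e^{-\ii p\alpha}\ch(\cF[g])\Big|\leq\big(c_\xi\,p^{-d}+C'\nu^{-1/2}\big)\,m(\cF).
\end{equation*}
Here $c_\xi$ is bounded as $p\to\infty$, and tends to $1$ if $\xi=1$. The constants $C,C'$ may depend on $p$, $\xi$ and $\operatorname{Lip}(g)$, but not on $\nu$ or $\cF$.
\end{lemma}

\begin{proof}
The coefficients of $\cF$ are fixed combinations of equivariant Euler characteristics of $\cF\otimes\Theta$, for finitely many line bundles $\Theta$. So the first claim follows from Proposition \ref{ToricProp}$(d)$.

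Let $\iota\colon Y\to\PP$ be the embedding used to define $\sigma_{\ii p\alpha}$. By Riemann-Roch, $\int_Y\xi e^{-\ii p\alpha}\ch=\Xi\circ\iota_*$ for a functional $\Xi$ on $K(\PP)$. By Proposition \ref{ProjProp}$(ii)$ we can choose it so that $|\Xi|\leq c_\xi p^{-d}m$ on $\PP$. Also $m(\iota_*\cF)\leq(1+O(1/p))m(\cF)$.

By Beilinson's theorem, $\iota_*\cF$ is equivariantly isomorphic to a minimal complex with summands $\olo(-a)\otimes e^\mu$, where $0\leq a_j\leq N_j$. Their number is the total dimension of the cohomology of $\iota_*\cF$ twisted by certain fixed bundles. It is thus $O(m(\cF))$, by Proposition \ref{ToricProp}$(d)$. A nonzero entry of the differential lowers $|a|=\sum a_j$ by some $e\geq1$. It moves $\mu$ by at most $ew_0$, where $w_0$ bounds the weights of the coordinates of $\PP$.

Partition $M/\nu M$ into boxes $B$ with sides comparable to $\nu^{1/2}$. After translating the partition, we may assume that only a fraction $O(\nu^{-1/2})$ of the summands have $\mu$ within $w_0\dim\PP$ of another box. The summands for which $\mu$ is at distance more than $w_0|a|$ from the complement of $B$ form a subcomplex $\cF_B$. The quotient by $\bigoplus_B\cF_B$ has $O(\nu^{-1/2})m(\cF)$ summands. Hence
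\begin{equation*}
\sum_Bm(\cF_B)\leq m(\iota_*\cF)+O(\nu^{-1/2})m(\cF).
\end{equation*}
Choose $\mu_B\in B$. By \eqref{Commute}, $\iota_*(\cF[g])=\sum_Bg(\mu_B/\nu)[\cF_B]+O(\nu^{-1/2})m(\cF)$. Applying $\Xi$ gives the result.
\end{proof}

\begin{lemma}\label{CycleLem}
Suppose that for each $\ell$ we have a class $\gamma\in K^{T[\nu]}(\cX)$ whose restrictions $\gamma_v$ to the $X_v$ satisfy $\sum_{v\in\Gamma}\|\gamma_v\|=O(\ell^n)$. Then there are a subsequence and a Lagrangian cycle $\cC$ in $\Gamma^\circ\times\TT$ such that
\begin{equation*}
\cC(g\,\pi_\psi^*dy)=\lim_\ell\nu^{-n}\sum_{v\in\Gamma}b_v\int_{X_v}\ch\big(\olo(\nu\psi_\ell)\big)\ch\big(\gamma_v[g(v,\cdot)]\big)
\end{equation*}
for all $g\in C_c^\infty(\Gamma^\circ\times\TT)$. Here $(\psi,\psi_\ell)$ is $(\psi_a,\psi_{a,\ell})$ with $a\leq j$, or $(tu',tu_\ell)$ with $t\in\Z$.
\end{lemma}

\begin{proof}
Orient the cells $Q$ near $\Gamma$, the $n$-cells positively. Let $Q^\perp\subset M_\R$ be the annihilator of the directions of $Q$. We define $\Z[M]$-linear maps $c_Q$ from $K^T(X_Q)$ to compactly supported integral polyhedral currents of dimension $n-\dim Q$ in $M+Q^\perp$. For an $n$-cell, $c_Q(e^\mu)$ is the point $\mu$. In general we require
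\begin{equation}\label{Chain}
\partial c_Q(\gamma)=(-1)^{\dim Q+1}\sum_{Q'}[Q':Q]\,c_{Q'}(\gamma|_{X_{Q'}}),
\end{equation}
where $[Q':Q]$ is the incidence number of $Q$ in the boundary of $Q'$.

By descending induction, the right side of \eqref{Chain} is a cycle in $M+Q^\perp$, a disjoint union of affine spaces. If $\dim Q=n-1$ it has degree zero on each line, because the two weights of a line bundle on $X_Q$ differ by an element of $Q^\perp$. So $c_Q(\gamma)$ exists. It is unique, being compactly supported and of top dimension.

For an ample line bundle on $X_v$, the current $c_v$ is its positively oriented weight polytope in $M_\R$. The character lattice of the torus of $X_v$ has index $b_v$ in $M$. Since ample line bundles span $K(X_v)$, we obtain
\begin{equation}\label{Polytope}
\int_{c_v(\gamma)}dy=b_v\int_{X_v}\ch(\gamma)\quad\text{for all }\gamma\in K^T(X_v).
\end{equation}

For the given classes, $\nu^{-1}c_Q(\gamma)$ is a current in $\TT$. Put $\cC_\ell=\sum_{Q\subset\Gamma}Q\times\nu^{-1}c_Q(\gamma)$. Each term is Lagrangian. By \eqref{Chain}, $\cC_\ell$ has no boundary over a given compact subset of $\Gamma^\circ$ once $\ell$ is large. By periodicity each basis element contributes mass $O(\ell^{-n})$, so the masses of the $\cC_\ell$ are bounded. The Federer-Fleming theorem \cite[4.2.17]{Fed} gives a subsequential limit $\cC$. It is a Lagrangian cycle, since the condition $\cC\llcorner\omega^\vee=0$ is closed under weak limits.

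To prove the formula, repeat the construction in $M_\R\times M_\R$, with coordinates $(y,y')$. For an $n$-cell put $\hat c_Q(e^\mu)=(\mu,\nu\nabla\psi_\ell|_Q)$. For the other cells, solve \eqref{Chain} on the basis elements, within translates of $Q^\perp\times Q^\perp$, and extend linearly. The solutions are no longer unique. But up to translation only finitely many cases occur, so they can be chosen with bounded mass and bounded distance from the points attached to the adjacent $n$-cells. By uniqueness of $c_Q$, the images of $\hat c_Q(\gamma)$ under $y$ and $y+y'$ are $c_Q(\gamma)$ and $c_Q(\gamma\otimes\olo(\nu\psi_\ell))$.

The resulting currents $\hat\cC_\ell$ in $\Gamma\times\TT\times M_\R$ have bounded mass and project to $\cC_\ell$. They lie within $O(1/\ell)$ of the graph $y'=\nabla\psi(x)$. Any limit is thus a locally integral current in this graph which projects to $\cC$, so it is the lift of $\cC$. Now evaluate on $g\bigwedge_jd(y_j+y_j')$. Only vertices contribute, and $g$ varies by $O(1/\nu)$ on the current of each $e^\mu\gamma_b$. The formula follows from \eqref{Polytope}.
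\end{proof}

\subsection{Approximate solutions and Theorem \ref{MainThm}}
Put $v_0=|Z_{\ii\omega}(E)|$. For $j\leq\infty$, and a Lagrangian cycle defined near the supports of the $\rho_i$ with $i\leq j$, set
\begin{equation*}
\cD_j(\cC)=\sum_{a\leq i\leq j}2^i\,\big\|\pi_{\psi_a*}(\rho_i\cC)-I(E,\psi_a)\big\|,
\end{equation*}
where the norm is the total variation. Both $\Vol$ and $\cD_j$ are lower semicontinuous under weak convergence.

\begin{prop}\label{ApproxProp}
Let $j$ and $\Gamma$ be as in Lemma \ref{ApproxLem}, and let $0<\lambda\leq1$ and $\eta>0$. There is a Lagrangian cycle $\cC$ in $\Gamma^\circ\times\TT$ with
\begin{equation*}
\Vol(\cC)+\lambda\cD_j(\cC)\leq v_0+\lambda+\eta.
\end{equation*}
\end{prop}

\begin{proof}
It is enough to obtain an error $O(\eta)$ for small $\eta$. Choose the data of Lemma \ref{ApproxLem} so that $|Z_{\ii[u_\ell]}(E)|\leq v_0+\eta$, and so that the form $\Omega'$ defined by $u'$ satisfies $|\Omega|\leq(1+\eta)|\Omega'|$ on Lagrangian planes over $\Gamma$. Next choose $p$ large and divisible, in terms of $\eta$, $j$ and the finite list. For each large $\ell$ choose $q$ large and divisible, and put $k=q\nu$. Let $\cE$ be a $\tilde T[k]$-equivariant semistable model for $\beta=\ii c_1(\olo(u_\ell))$.

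\emph{Step 1: choosing a Frobenius summand.} The map $F_q\colon\cX\to\cX$ is the quotient by $\tilde T[q]$. For a $\tilde T[k]$-equivariant object $\cG$ and a character $\kappa\in\{0,\dots,q-1\}^{n+1}$ of $\tilde T$, let $\cG_\kappa$ be the $\tilde T[q]$-invariant part of $F_{q*}(\cG\otimes e^{-\kappa})$. It is $\tilde T[\nu]$-equivariant. For an effective toric divisor $D$ we have $F_q^*D=qD$. So, forgetting group actions,
\begin{equation}\label{Filtration}
\bigoplus_\kappa\cG_\kappa|_D\ \text{ is an extension of the objects }F_{q*}(\cG(-cD)|_D),\quad0\leq c<q.
\end{equation}
Define
\begin{equation*}
V(\kappa)=\nu^{-n}\sum_{v\in\Gamma}b_v\,m_{\ii p\omega_v}(\cE_\kappa|_{X_v}).
\end{equation*}
For $v\in\Gamma$ we have $k\beta|_{X_v}=\ii qp\,\omega_v$. By Proposition \ref{ToricProp}$(a),(b)$, twisting by $-cX_v$ and then applying $F_{q*}$ multiplies masses by at most $1+\eta$. This holds uniformly in $c<q$ once $p$ is large. By \eqref{Filtration} and Proposition \ref{LangtonProp}, the mean of $V$ over the $q^{n+1}$ characters is at most $v_0+O(\eta)$.

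For $a\leq i\leq j$ and $0<t<1$, put $\cG^a=\cE\otimes\olo(k\psi_{a,\ell})$ and $D_{i,t}=\sum_{\rho_i(v)<t}b_vX_v$. Define
\begin{equation*}
R_{a,i}(\kappa)=\nu^{-n}\int_0^1\dim H^*(\cG^a_\kappa|_{D_{i,t}})\,dt.
\end{equation*}
On a component $X_v$ of $D=D_{i,t}$, the bundle $\olo(D)$ is trivial if $v\notin\Gamma$. If $v\in\Gamma$ it belongs to a finite list, so $\pm cD\leq qp\,\omega_v$ on $X_v$ for $c<q$. The sheaf $\olo_D$ has a filtration, independent of $k$, with $b_v$ line bundles on each of its components. Thus \eqref{Filtration}, Proposition \ref{ToricProp}$(d)$ and Proposition \ref{TightProp} bound the mean of $R_{a,i}$ by
\begin{equation*}
C_ak^{-n}\sum_vb_v(1-\rho_i(v))\,m(\cE_v)\leq2C_a\eta_i.
\end{equation*}
Here we also used the uniform convergence $\rho_{i,\ell}\to\rho_i$. By the choice of the $\eta_i$, some $\kappa$ satisfies
\begin{equation}\label{GoodSummand}
V(\kappa)+\lambda\sum_{a\leq i\leq j}2^iR_{a,i}(\kappa)\leq v_0+\lambda+O(\eta).
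\end{equation}
Fix such a $\kappa$ for each $\ell$, and put $\gamma=[\cE_\kappa]$. By Lemma \ref{LocalLem} these classes satisfy the hypothesis of Lemma \ref{CycleLem}. Let $\cC$ be the resulting cycle. We may assume that $V(\kappa)$ and the $R_{a,i}(\kappa)$ converge.

\emph{Step 2: the volume.} Apply Lemma \ref{CycleLem} to $\psi=tu'$. Both sides are polynomials in $t$ of degree at most $n$, so the formula extends to $t=-\ii$. The form on the left then becomes $\ii^{-n}\Omega'$. Lemma \ref{LocalLem}, with $\xi=1$, gives $|\cC(g\,\Omega')|\leq(1+\eta)\lim V(\kappa)$ for $|g|\leq1$. Hence
\begin{equation}\label{VolBound}
\Vol(\cC)\leq(1+\eta)^2\lim V(\kappa).
\end{equation}

\emph{Step 3: intersection numbers.} Let $g$ be smooth on $\TT$, with $|g|\leq1$. Write $\chi$ for equivariant Euler characteristics. For an equivariant line bundle on $X$ with potential $f$, the multiplicity of $\mu$ in $\chi$ is the degree of $\nabla f$ at $\mu$, except on the hyperplanes attached to the rays of $\Sigma$ \cite{KT}. All multiplicities are bounded in terms of $\Sigma$. Passing to the summand $\kappa$ retains the weights in one class modulo $qM$ and rescales them by $1/q$. Apply this to the terms of $F_k^*E\otimes\olo(kh_{\psi_a})$. We obtain Riemann sums of mesh $1/\nu$, so
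\begin{equation}\label{DH}
\nu^{-n}\chi(\cG^a_\kappa|_{\cX_1})[g]\longrightarrow\int_\TT g\,dI(E,\psi_a).
\end{equation}

The fibres $\cX_1$ and $\cX_0$ have the same class in $K^T(\cX)$. So, with $D=D_{i,t}$,
\begin{equation*}
\chi(\cG^a_\kappa|_{\cX_1})=\chi(\cG^a_\kappa|_D)+\chi(\cG^a_\kappa(-D)|_{\cX_0-D}).
\end{equation*}
Apply $\nu^{-n}(\,\cdot\,)[g]$ and integrate in $t$. The first term contributes at most $R_{a,i}(\kappa)$ in modulus. By the projection formula, the second is a sum, over the vertices with $\rho_i(v)\geq t$, of $b_v$ terms
\begin{equation*}
\chi(X_v,\gamma_v\otimes\olo(\nu\psi_{a,\ell})\otimes\Theta)[g],
\end{equation*}
where $\Theta$ belongs to a finite list of equivariant line bundles.

The weights of $\olo(\nu\psi_{a,\ell})$ on $X_v$ are $\nu\nabla\psi_a(v)+O(p)$. Put $g_v=g\circ\pi_{\psi_a}(v,\cdot)$. By \eqref{Commute} and Riemann-Roch, up to an error $o(1)\|\gamma_v\|$ as $\ell\to\infty$, each term equals
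\begin{equation*}
\int_{X_v}\ch(\olo(\nu\psi_{a,\ell}))\ch(\gamma_v[g_v])\ch(\Theta)\td(X_v).
\end{equation*}
We can write $\ch(\olo(\nu\psi_{a,\ell}))(\ch(\Theta)\td(X_v)-1)=e^{-\ii p\omega_v}\sum_d\xi_d$, with $\xi_d\in H^{2d}(X_v)$ of size $O(p^{d-1})$. So by Lemma \ref{LocalLem}, dropping the factor $\ch(\Theta)\td(X_v)$ changes the total by $(O(1/p)+o(1))V(\kappa)$. The integral in $t$ gives the vertex $v$ the weight $\rho_i(v)$. Lemma \ref{CycleLem} and \eqref{DH} therefore give
\begin{equation*}
\big\|\pi_{\psi_a*}(\rho_i\cC)-I(E,\psi_a)\big\|\leq\lim R_{a,i}(\kappa)+O(1/p).
\end{equation*}
Together with \eqref{GoodSummand} and \eqref{VolBound}, this proves the proposition for large $p$.
\end{proof}

\begin{thm}\label{MainThm}
Let $E$ satisfy the assumptions of Theorem \ref{MainIntro}$(ii)$. Then $E$ is represented by a special Lagrangian cycle $\cC$, with
\begin{equation*}
\int_\cC\Omega=\ii^n\int_Xe^{-\ii\omega}\ch(E),\qquad\Vol(\cC)=|Z_{\ii\omega}(E)|.
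\end{equation*}
This applies to a line bundle $L$ whenever $L^k$ is $\sigma_{\ii k\omega}$-semistable for all large $k$ and $\ii[\omega]-c_1(L)\notin\cW$.
\end{thm}

\begin{proof}
First let $\cC$ be any Lagrangian cycle in $\cU$ for which $\Vol(\cC)$ and $\cD_\infty(\cC)$ are finite. Letting $i\to\infty$, dominated convergence gives $\pi_{\psi_a*}\cC=I(E,\psi_a)$ for all $a$. Both sides depend weakly continuously on $\psi$ for the seminorm of Section \ref{ApproxSec}. So $\cC$ represents $E$. In particular
\begin{equation*}
\int_\cC\pi_{tu}^*dy=\int_Xe^{t\omega}\ch(E)\qquad(t\in\R).
\end{equation*}
Both sides are polynomials in $t$. Setting $t=-\ii$ gives the formula for $\int_\cC\Omega$. Hence $\Vol(\cC)\geq v_0$, with equality only if $\cC$ is special.

Now fix $\lambda$ in Proposition \ref{ApproxProp}. Let $j\to\infty$ and $\eta\to0$, and let $\Gamma$ exhaust $N_\R$. The cycles have bounded volume, so by the Federer-Fleming theorem a subsequence converges to a Lagrangian cycle $\cC_\lambda$ in $\cU$. By lower semicontinuity,
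\begin{equation*}
\Vol(\cC_\lambda)+\lambda\cD_\infty(\cC_\lambda)\leq v_0+\lambda.
\end{equation*}
The first paragraph gives $\Vol(\cC_\lambda)\geq v_0$, and so $\cD_\infty(\cC_\lambda)\leq1$. Let $\cC$ be a subsequential limit as $\lambda\to0$. Then $\cD_\infty(\cC)\leq1$ and $\Vol(\cC)\leq v_0$. By the first paragraph again, $\cC$ represents $E$ and is special.

For a line bundle as in the statement, Proposition \ref{ToricProp}$(a)$ shows that $\ii[\omega]-c_1(L)$ lies in $\cS$, hence in the open set $\cS\setminus\cW$. Lemma \ref{RankOneLem}, twisted by $L^k$, then gives the assumptions of Theorem \ref{MainIntro}$(ii)$.
\end{proof}

\end{document}
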